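# Computing modular polynomials at the cost of one multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the classical modular polynomial $\Phi_\ell$ deterministically and unconditionally in $O(\mathsf M(\ell^3\log\ell))\subseteq O(\ell^3\log^2\ell)$ bit operations, where $\mathsf M$ is the cost of integer multiplication. This removes a factor $\log\ell$ from the bound of Kunzweiler and Robert. We also compute $\Phi_\ell$ modulo any integer in quasi-linear time, and we evaluate $\Phi_\ell(X,j_0)$ in large characteristic in time subquadratic in $\ell$.

## 1. Introduction

Let $\ell$ be a prime. The polynomial $\Phi_\ell\in\mathbb Z[X,Y]$ has degree $\ell+1$ in each variable, and its coefficients are at most $\exp(6\ell\log\ell+18\ell)$ in absolute value [BS]. It therefore occupies $O(\ell^3\log\ell)$ bits.

Let $\mathsf M(n)$ bound the cost of multiplying $n$-bit integers, with $\mathsf M(n)/n$ nondecreasing and $\mathsf M(2n)=O(\mathsf M(n))$. One may take $\mathsf M(n)=O(n\log n)$ [HH]. We count bit operations with random access to memory.

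### Previous results

**Over $\mathbb Z$.** Enge [E] gave the first quasi-linear algorithm. Bröker, Lauter and Sutherland [BLS] obtained expected time $O(\ell^3\log^3\ell\log\log\ell)$ under GRH. Kunzweiler and Robert [KR] proved that bound unconditionally for a randomised algorithm, and noted that it becomes $O(\ell^3\log^3\ell)$ with [HH]. This is the best bound I know of. In these algorithms, product trees contribute a factor $\log\ell$ on top of the cost of multiplication.

**Modulo a prime $p$.** The algorithm of [KR] takes time $\ell^2(\log p+\log\ell)^{O(1)}$, given a supersingular curve with known endomorphism ring. Other algorithms quadratic in $\ell$ appear in [L, R]. I know of no earlier bound that is quasi-linear in the output size for every modulus.

**Evaluation.** Sutherland [Su] computes $\Phi_\ell(X,j_0)$ for $j_0\in\mathbb F_q$ in time $\tilde O(\ell^3+\ell^2\log q)$ under GRH. The later algorithms for general $j_0$ are also at least quadratic in $\ell$; see [CELMP].

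### New results

**Theorem 1.** *A deterministic algorithm computes $\Phi_\ell\in\mathbb Z[X,Y]$ in*
$$O\big(\mathsf M(\ell^3\log\ell)\big)$$
*bit operations, and in particular in $O(\ell^3\log^2\ell)$.*

**Theorem 2.** *A deterministic algorithm computes $\Phi_\ell \bmod m$, for any integer $m\ge2$, in $\tilde O(\ell^2\log m)$ bit operations.*

**Theorem 3.** *There are an absolute constant $\delta>0$ and positive integers $\mathfrak d_\ell\le 2^{\ell^{1/100}}$ with the following property. If $\mathbb F_q$ has characteristic $p>\ell$ and $p\nmid\mathfrak d_\ell$, then for any $j_0\in\mathbb F_q$ one can compute $\Phi_\ell(X,j_0)$ deterministically in $\ell^{2-\delta}\,\tilde O(\log q)$ bit operations.*

All three results are unconditional. Multiplication below $n\log n$ has recently been announced [O]. We do not use it, but any such improvement passes to Theorem 1. The hypothesis of Theorem 3 holds for large $p$ in the point-counting range $\ell=O(\log p)$. Theorems 1 and 3 are asymptotic statements, and I make no practical claim for them.

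### Method and credit

Level structure makes modular equations smaller. This is classical for Weber's function; see [BLS, EK]. Modular curves of genus zero save only a constant factor. Houben and Streng [HS] used curves of higher genus for class polynomials.

We use $X(N)$, where $N\approx\ell^\varepsilon$ is a power of two. The proof of Theorem 1 has three steps.

1. We add a small effective divisor to the $\ell$-th Hecke correspondence so that the sum is the zero divisor of one function $F$ on $X(N)^2$ (§4–5).
2. The function $F$ is invariant under a group of order about $N^3$, so few Fourier coefficients determine it. We compute these with a power saving (§6).
3. We take norms down the tower $X(N)\to X(N/2)\to\dots\to X(1)$. The costs form a convergent series (§7).

The product formula for $F$ is of Borcherds type [B2], and we prove it directly. Computing such products through their logarithms appears in [GKR]. Recovering $\Phi_\ell$ from local expansions is the strategy of the classical $q$-expansion method and of [KR]. We also rely on the composition algorithm of Kinoshita and Li [KL].

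## 2. Tools

### Algorithms

Let $R$ be a commutative ring. Let $\mathsf P(n)$ bound the cost of multiplying polynomials of length $n$ over $R$, with the same regularity assumptions as for $\mathsf M$. Counted in ring operations, $\mathsf P(n)=\tilde O(n)$. For (A1) and (A2), see [GG, Ch. 8–10].

**(A1)** For polynomials or truncated series with $n$ coefficients in one or two variables, multiplication, inversion of a unit series and division by a monic polynomial cost $O(\mathsf P(n))$. By Newton iteration, so does an exponential modulo $s^L$ when $L!$ is invertible.

**(A2)** Let $\xi_1,\dots,\xi_d,\phi_1,\dots,\phi_d\in R[z]/(z^n)$. Each of the following costs $O(\mathsf P(dn)\log 2d)$:

- computing $\prod_i(Z-\xi_i)$ and $\sum_i\phi_i\prod_{i'\ne i}(Z-\xi_{i'})$;
- reducing a polynomial of degree at most $d$ in $Z$ modulo monic polynomials of total degree $d$, and in particular evaluating it at all $\xi_i$.

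**(A3)** Composition of series modulo $s^n$ takes $\tilde O(n)$ ring operations [KL]. By Newton iteration, so does reversion of a series $s+O(s^2)$.

### Modular forms

Let $N=2^K\ge8$, $\zeta=e^{2\pi i/N}$, $\Gamma=\Gamma(N)$ and $\mathcal X=X(N)$. The group $G=\mathrm{SL}_2(\mathbb Z/N)/\pm1$ has order $d=3N^3/8$, and $\mathcal X$ has $h=d/N$ cusps. Write $M_k$ and $S_k$ for the modular forms and cusp forms on $\Gamma$. Put
$$s=e^{2\pi i\tau/N},\qquad t=e^{2\pi i\tau'/N},\qquad x=1/j(\tau),\qquad y=1/j(\tau').$$
We write $[s^n]\phi$ for a Fourier coefficient, and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

For $v\in V=(\mathbb Z/N)^\times/\pm1$, let $\langle v\rangle\in\mathrm{SL}_2(\mathbb Z)$ lift $\mathrm{diag}(v,v^{-1})$. The set $\mathcal C=\{\langle v\rangle\infty\}$ consists of the cusps whose denominator is divisible by $N$.

**(M1)** Every form of weight at least 2 on $\Gamma$ is a polynomial in the weight-one Eisenstein series
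$$E_{(a,b)}=\text{const}+\sum_{\pm}\ \sum_{m,n\ge1,\ m\equiv\pm a\ (N)}\pm\,\zeta^{\pm bn}s^{mn}.$$
This is Khuri-Makdisi's theorem [KM]; see also [BN, §2]. One has $E_{(a,b)}|g=E_{(a,b)g}$. The constant terms are explicit elements of $\frac1{2N}\mathbb Z[\zeta]$ with conjugates of size $O(N)$.

Consequently, for $2\le k\le N^{O(1)}$, a basis of $M_k$ consisting of monomials in these series can be found in $N^{O(1)}$ bit operations. One raises the weight step by step and does linear algebra on the expansions up to the valence bound $kd/12$.

**(M2)** The spaces $M_2$ and $S_2$ have bases with integer expansions, and the operators $\langle v\rangle$ preserve integrality [DI, §12.3]. Here $\tau\mapsto N\tau$ identifies them with spaces of forms on $\Gamma_1(N^2)$. An integral form of weight $k$ on $\Gamma_0(N^2)$ that is nonzero modulo a prime has order at most $kN^2/8$ modulo that prime [St].

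**(M3)** For an odd prime $\ell$, the Hecke operator $T_\ell$ on $S_2$ is normal for the Petersson product and satisfies $[s^1]T_\ell\omega=[s^\ell]\omega$. Its eigenvalues have modulus at most $2\sqrt\ell$ (Eichler–Shimura–Igusa).

We also use the forms $\wp_{(a,b)}=(2\pi i)^{-2}\wp\big(\frac{a\tau+b}N;\tau\big)\in M_2$, for $(a,b)\not\equiv0$. They satisfy $\wp_{(a,b)}|g=\wp_{(a,b)g}$, and $\wp_{(a,b)}$ determines $\pm(a,b)$. Their expansions are
$$\wp_{(a,b)}=\text{const}+\sum_{\pm}\ \sum_{m,n\ge1,\ m\equiv\pm a\ (N)}n\zeta^{\pm bn}s^{mn}-2\sum_{m,n\ge1}ns^{Nmn},\tag{1}$$
with explicit constant terms in $\mathbb Z[\zeta,1/6]$.

## 3. Level one: proof of Theorem 2

In this section only, $s=e^{2\pi i\tau}$, $t=e^{2\pi i\tau'}$ and $L=\ell+2$.

Let $f_n=t^{-n}+O(t)$ be the unique polynomial in $j(\tau')$ of this shape. Then $f_n=\mathcal T_nf_1$, where $\mathcal T_n$ sums over the $\mathrm{SL}_2(\mathbb Z)$-classes of integer matrices of determinant $n$. The Koike–Norton–Zagier identity [B1] reads
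$$j(\tau)-j(\tau')=s^{-1}\exp\Big(-\sum_{n\ge1}f_n(\tau')s^n/n\Big).$$
Replace $\tau'$ by $\gamma\tau'$ and multiply over the $\ell+1$ classes $\gamma$ of determinant $\ell$. Writing $f_\ell=\sum b(n)t^n$, we have
$$\mathcal T_\ell f_n=\mathcal T_nf_\ell=\sum_{ai=n}\sum_{e\in\mathbb Z} a\,b(ae)t^{ei}.$$
Therefore
$$(st)^{\ell+1}\Phi_\ell(j(\tau),j(\tau'))=(t^\ell-s)(t-s^\ell)\,U,\qquad U=\prod_{a,e\ge1}(1-s^at^e)^{b(ae)}.\tag{2}$$

Let $m_*=\prod_{p\mid m,\ p\le L}p^{\lfloor\log_pL\rfloor}$. We start modulo $m\,m_*^{\lceil\log_2L\rceil}$, an integer with $O(\log m\log^2\ell)$ bits.

Reverting $y(t)$ expresses $t^{-\ell}$ as a Laurent series in $y$. Its terms with exponent at most zero form $f_\ell$. One composition of length $O(L^2)$ then gives all $b(n)$ with $n<L^2$. These give
$$s\partial_s\log U=-\sum_{a,e,i\ge1}a\,b(ae)s^{ai}t^{ei}\pmod{(s^L,t^L)}$$
in $O(L^2)$ further operations.

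We recover $U$ by doubling the precision in $s$, always working modulo $t^L$. Suppose $U_0\equiv U \pmod{(m',s^n)}$, where $m_*\mid m'$. Modulo $m'$, write $U/U_0=1+\sum_{k\ge n}\epsilon_k(t)s^k$. Then
$$s\partial_s\log U-s\partial_s\log U_0\equiv\sum_k k\,\epsilon_ks^k\pmod{(m',s^{2n})}.$$
For $k<L$ we have $\gcd(k,m')\mid m_*$. So this congruence determines $\epsilon_k$ modulo $m'/m_*$ for $k<\min(2n,L)$. After $\lceil\log_2L\rceil$ steps we know $U$ modulo $(m,s^L,t^L)$.

Finally, multiply (2) by $(xy/st)^{\ell+1}$ and substitute $s=s(x)$ and $t=t(y)$. This takes $2L$ compositions of length $L$ and gives the polynomial $(xy)^{\ell+1}\Phi_\ell(1/x,1/y)$. The total is $\tilde O(\ell^2)$ ring operations. ∎

## 4. A small correction

### Conventions

From now on, $N=2^K$ lies in $[\ell^\varepsilon,2\ell^\varepsilon)$. The exponent in each bound $N^{O(1)}$ is absolute and independent of $\varepsilon$. We fix $\varepsilon>0$ so small that each of the finitely many such bounds is at most $\ell^{1/100}$ for large $\ell$. We assume that $\ell$ is large, so in particular $\log\ell\le N$. A computation is *cheap* if it takes $\ell N^{O(1)}$ operations.

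For a form $\phi$ of even weight, let $\phi_b$ be the part of its expansion with exponents $\equiv b\pmod N$. This is a projection onto an eigenspace of $T$, so $\phi_b$ is again a form, and it is cuspidal if $\phi$ is. Since $\langle v\rangle T=T^{v^2}\langle v\rangle$ in $G$, the exponents of $\phi_b|\langle v\rangle$ are $\equiv v^2b$.

Put $B=N^2/2$ and
$$I=\{(n,v)\in\mathbb Z_{>0}\times V:\ n\equiv v^2\ell \bmod N\},\qquad I_0=\{(n,v)\in I:\ n<B\}.$$
A *vector* is a finitely supported function $c$ on $I$, extended by zero. Let $\mathbf 1_\ell$ be the indicator of $(\ell,1)$. For $\omega\in M_2$, define
$$(c,\omega)=\sum_{n,v} c(n,v)\,[s^n]\,\omega|\langle v\rangle.$$
Note that $(c,\omega)=(c,\omega_\ell)$.

Call $c$ *admissible* if $(c,S_2)=0$. By Serre duality, this holds exactly when there is a function $f$ on $\mathcal X$ with poles only in $\mathcal C$ and
$$f|\langle v\rangle=\sum_nc(n,v)s^{-n}+O(1)\qquad(v\in V).\tag{3}$$
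By (M2), admissibility is a system of linear conditions over $\mathbb Q$.

We will use the form
$$\Theta=\frac{\eta(N\tau)^{16}}{\eta(N\tau/2)^8}=\frac{E_4(N\tau/2)-E_4(N\tau)}{240}=s^B+O(s^{2B}).$$
It has weight 4 on $\Gamma_0(N)$ and vanishes only at the cusps in $\mathcal C$.

**Lemma 4.** *The admissible vectors supported on $I_0$ have a basis $c_1,c_2,\dots$ of integer vectors with entries of size $N^{O(1)}$, computable in time $N^{O(1)}$. Moreover, the positive vector $c^+(n,v)=\sigma_3(B-n)$ on $I_0$ is admissible.*

*Proof.* For $\psi\in M_4$, put $c_\psi(n,v)=[s^{B-n}]\,\psi|\langle v\rangle$ on $I_0$. Since $1/\Theta=s^{-B}+O(1)$, the function $\psi_{-\ell}/\Theta$ satisfies (3) for $c_\psi$. Thus $c_\psi$ is admissible. Conversely, if $f$ satisfies (3) for a vector $c$ supported on $I_0$, then $f\Theta\in M_4$ and $c=c_{f\Theta}$.

Let $\psi$ run through the products of four series $2NE_{(a,b)}$. By (M1), the vectors $c_\psi$ span the space in question. Their coordinate vectors in the power basis of $\mathbb Z[\zeta]$ are integral and of size $N^{O(1)}$. They are admissible because the conditions are rational. Select a basis among them.

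For the last claim, take $\psi=E_4(\tau/N)/240$, which is fixed by every $\langle v\rangle$. ∎

**Lemma 5.** *There is an integer vector $c_0$, equal to $\mathbf 1_\ell$ outside $I_0$, with $(c_0,M_2)=0$.*

*Proof.* Consider the space of rational forms $\omega\in M_2$ with $\omega=\omega_\ell$. Suppose that, on this space, the functional $[s^\ell]\omega$ is not an integer combination of the functionals $[s^n]\omega|\langle v\rangle$ with $(n,v)\in I_0$. By lattice duality, some $\omega$ makes all the latter integral while $[s^\ell]\omega\notin\mathbb Z$.

Let $e>1$ be the least common denominator of the coefficients of $\omega$, and let $p$ be a prime dividing $e$. By (M2), every $e\omega|\langle v\rangle$ is integral and nonzero modulo $p$. Each has order at least $B$ modulo $p$.

Their product over $v\in V$ corresponds to a form of weight $2|V|$ on $\Gamma_0(N^2)$. Modulo $p$ it is nonzero and has order at least $|V|N^2/2$. This contradicts Sturm's bound $|V|N^2/4$. ∎

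**Lemma 6.** *For all $\omega\in S_2$,*
$$|[s^\ell]\omega|\le \sqrt\ell\,N^{O(1)}\max_{(n,v)\in I_0}\big|[s^n]\omega|\langle v\rangle\big|.$$

*Proof.* We may assume that $\omega=\omega_\ell$ and that the maximum is at most 1. By (M3), it suffices to bound the Petersson norm of $\omega$ by $N^{O(1)}$, because the first coefficient of a cusp form is at most a constant times its norm.

Let $\Omega$ be $\mathcal X$ with the discs $\langle v\rangle\{\operatorname{Im}\tau>2/N\}$ removed. An element of $\Gamma_0(N)$ that does not fix $\infty$ sends a point with $\operatorname{Im}\tau\ge1/N$ to a point with imaginary part at most $1/N$. Hence $\Omega$ contains the annuli $\langle v\rangle\{1/N\le\operatorname{Im}\tau\le2/N\}$.

The form $\phi=\omega/\Theta$ has weight $-2$. So $\mu=|\phi|/\operatorname{Im}\tau$ is $\Gamma$-invariant, and it tends to zero at the cusps outside $\mathcal C$. It is subharmonic, since $\log|\phi|$ and $-\log\operatorname{Im}\tau$ are. Its maximum $\mu_0$ on $\Omega$ is therefore attained on some circle $\langle v\rangle\{\operatorname{Im}\tau=2/N\}$.

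Write $\phi|\langle v\rangle=\phi^-+\phi^+$, where $\phi^+$ is holomorphic for $|s|<1$ and
$$\phi^-=\sum_{n<B}\big([s^n]\omega|\langle v\rangle\big)s^{n-B}.$$
For $\operatorname{Im}\tau\le2/N$ we have $|\phi^-|\le e^{2\pi}B$. The maximum principle for $\phi^+$ gives
$$\frac{2\mu_0}N\le e^{2\pi}B+\max_{\operatorname{Im}\tau=1/N}|\phi^+|\le2e^{2\pi}B+\frac{\mu_0}N.$$
Thus $\mu_0=O(N^3)$.

For $g\in\mathrm{SL}_2(\mathbb Z)$, the form $\Theta|g$ is a combination, with coefficients of modulus at most 1, of two functions $E_4((a\tau+b)/e)$ with $ae\le N$. So it has size $N^{O(1)}$ for $\operatorname{Im}\tau\ge1/N$. It follows that the invariant function
$$\operatorname{Im}\tau\cdot|\omega|=\mu\cdot(\operatorname{Im}\tau)^2|\Theta|$$
is at most $N^{O(1)}$ at every point $g\tau\in\Omega$ with $1/N\le\operatorname{Im}\tau\le1$. These points include the boundary of $\Omega$, so Schwarz's lemma extends the bound to the removed discs.

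Hence every $\omega|g$ has size $N^{O(1)}$ on the line $\operatorname{Im}\tau=1/2$. By Schwarz's lemma again, it has size at most $N^{O(1)}|s|$ above that line. Integrating over the $d$ translates of the standard fundamental domain bounds the Petersson norm. ∎

**Proposition 7.** *In $\ell N^{O(1)}$ bit operations one can compute a vector $c_0$ as in Lemma 5 and integers $\beta_i$ of $N^{O(1)}$ bits such that the admissible integer vector*
$$c=c_0+d\sum_{i\ge1}\beta_ic_i$$
*satisfies $0\le c(n,v)\le\sqrt\ell\,N^{O(1)}$ on $I_0$.*

*Proof.* Expand a basis of $M_2$ to order $\ell$, and find $c_0$ by solving a linear Diophantine system in polynomial time.

By Lemma 6 and duality, there is a vector $c'$ on $I_0$ of norm at most $\sqrt\ell N^{O(1)}$ such that $\mathbf 1_\ell+c'$ is admissible. The solution of least Euclidean norm is rational and is found by linear algebra.

Choose an integer $\rho\le\sqrt\ell N^{O(1)}$ such that every entry of $c^\sharp=\mathbf 1_\ell+c'+\rho c^+$ on $I_0$ is at least $d\sum_{i\ge1}\|c_i\|_\infty$. The difference $c^\sharp-c_0$ is admissible and supported on $I_0$. So it equals $d\sum_{i\ge1}\alpha_ic_i$ with $\alpha_i\in\mathbb Q$. Take $\beta_i=\lfloor\alpha_i\rfloor$. ∎

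## 5. An equation for the corrected correspondence

### Correspondences

For $(n,v)\in I$, let $Z_{n,v}$ be the divisor on $\mathcal X^2$ formed by the graphs $\tau'=\gamma\tau$ of the integer matrices with
$$\det\gamma=n,\qquad\gamma\equiv\pm v\,\mathrm{diag}(1,\ell)\pmod N.$$
Representatives modulo $\pm\Gamma$ are $\langle v/a\rangle\left(\begin{smallmatrix}a&Nb\\0&e\end{smallmatrix}\right)$, with $ae=n$ and $0\le b<e$.

For an integer vector $c$, put $D_c=\sum c(n,v)Z_{n,v}$. Write $D_c(P)$ and $D_c^t(Q)$ for its restrictions to $\{P\}\times\mathcal X$ and $\mathcal X\times\{Q\}$.

Let $g^\sigma=\mathrm{diag}(1,\ell)\,g\,\mathrm{diag}(1,\ell)^{-1}$, which defines an automorphism of $G$. The congruence condition on $\gamma$, and the resulting condition on its adjugate, give
$$D_c(gP)=g^\sigma D_c(P),\qquad D_c^t(Q)=\langle\ell\rangle D_c(Q).\tag{4}$$

The representatives show that $D_c$ meets $\{\infty\}\times\mathcal X$ only over $\mathcal C$. In the coordinates $(\tau,\langle w\rangle\tau')$, its local equation is
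$$\Lambda_{\langle w\rangle}(s,t)=\prod_{a,e\ge1}(t^e-s^a)^{c(ae,\,aw)}.\tag{5}$$
Accordingly, put $\Lambda_{\langle w\rangle T^b}(s,t)=\Lambda_{\langle w\rangle}(s,\zeta^bt)$, and put $\Lambda_g=1$ if $g\infty\notin\mathcal C$.

By (5) and (1), the multiplicity of $\langle w\rangle\infty$ in $D_c(\infty)$ is $\sum_{a,e}e\,c(ae,aw)=(c,\wp_{(1/w,0)})$. In particular,
$$D_{c_0}(\infty)=0.\tag{6}$$

### Hecke operators on functions

For odd $m$, let $\mathcal T_m\phi=\sum\phi\circ\gamma$, summed over the $\Gamma$-classes of matrices with $\det\gamma=m$ and $\gamma\equiv\mathrm{diag}(m,1)\pmod N$. Upper triangular representatives give
$$[s^n](\mathcal T_m\phi)|g=\sum_{ai=m,\ i\mid n}a\,[s^{na/i}]\,\phi|g_a,\qquad g_a=\mathrm{diag}(m,1)\,g\,\mathrm{diag}(i,a)^{-1}\in G.\tag{7}$$

Put $\phi^\natural=\phi+\phi|\left(\begin{smallmatrix}1&0\\N/2&1\end{smallmatrix}\right)$ and $(\mathcal T_2\phi)(\tau)=\phi^\natural(2\tau)$. This function is again $\Gamma$-invariant. Putting $\mathrm{diag}(2,1)g$ in Hermite form gives a $g'\in G$ such that
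$$(\mathcal T_2\phi)|g\ \text{ is }\ \phi^\natural|g'\ \text{ evaluated at }\ 2\tau,\ \ \tau/2\ \text{ or }\ (\tau+1)/2.\tag{8}$$
For odd $m$, set $\mathcal T_{2^bm}=\mathcal T_2^b\mathcal T_m$.

**Lemma 8.** *Let $c$ be an admissible integer vector, and let $f$ satisfy (3). Then $\mathcal T_mf$ has poles only in $\mathcal C$, and $(\mathcal T_mf)|\langle w\rangle$ has principal part*
$$\sum_{ai=m}\ \sum_{e\ge1}a\,c(ae,aw)\,s^{-ei}.\tag{9}$$
*Moreover, $D_c(P)\sim D_c(\infty)$ for all $P$, and $D_c\sim D_c^t(\infty)\times\mathcal X+\mathcal X\times D_c(\infty)$.*

*Proof.* For odd $m$, apply (7). If $g=\langle w\rangle$ then $g_a=\langle aw\rangle$. If $g\infty\notin\mathcal C$ then $g_a\infty\notin\mathcal C$.

Now let $\phi$ have poles only in $\mathcal C$. Then $\phi^\natural$ has the same principal parts on $\mathcal C$, and all its poles have denominators divisible by $N/2$. So $\mathcal T_2\phi$ has poles only in $\mathcal C$. Choosing $\langle w\rangle$ diagonal modulo $2N$ shows that $\mathcal T_2$ acts on the principal parts by $s\mapsto s^2$. Replacing $m$ by $2m$ has the same effect on (9), since only odd $a$ contribute. This proves the first assertion.

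Let $\omega\in S_2$, viewed as the differential $\omega\,ds/s$. The sum of $t^r\,dt/t$ over the solutions of $t^e=s^a$ equals $a\,s^{ai}\,ds/s$ if $r=ei$, and vanishes if $e\nmid r$. By (5), the $m$-th coefficient of the pullback of $\omega$ through $D_c$ is therefore
$$\sum_w\sum_{ai=m}\sum_ea\,c(ae,aw)\,[s^{ei}]\omega|\langle w\rangle.$$
By (9), this is the sum of the residues of $(\mathcal T_mf)\,\omega\,ds/s$, which is zero. Hence $D_c$ induces the zero endomorphism of the Jacobian, that is, $D_c(P)\sim D_c(\infty)$. The seesaw principle gives the last claim. ∎

### The function $F$

Fix $c$ from Proposition 7, and let $f$ satisfy (3). Put $D=D_c$, $\nu=\deg D(\infty)$ and $\nu_i=\deg D_{c_i}(\infty)$. The divisor $D$ is effective, and
$$\ell+1\le\nu\le\ell+1+\sqrt\ell N^{O(1)}.$$
By (6), $\nu=d\sum\beta_i\nu_i$.

Let $J$ be the polar divisor of $x$ on $\mathcal X$. Then $\sum_{g\in G}g\kappa\sim J$ for every cusp $\kappa$. Lemma 8 and (4) give
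$$d\,D_{c_i}(\infty)\sim\sum_gD_{c_i}(g\infty)=\sum_gg^\sigma D_{c_i}(\infty)\sim\nu_iJ.$$
Choose functions $u_i$ with divisors $dD_{c_i}(\infty)-\nu_iJ$. By (6), the function $u=\prod u_i^{\beta_i}$ has divisor $D(\infty)-(\nu/d)J$.

Finally, let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, let $Q_0=S\infty\notin\mathcal C$, and let $u^*=u\circ(\langle\ell\rangle S^\sigma)^{-1}$. By (4), $u^*$ has divisor $D^t(Q_0)-(\nu/d)J$.

**Proposition 9.** *There is a function $F$ on $\mathcal X^2$ with divisor $D-\frac\nu d(J\times\mathcal X+\mathcal X\times J)$ and with $F(\infty,\cdot)=u$. For all $g\in G$ it satisfies*
$$F(gP,g^\sigma Q)=F(P,Q)\tag{10}$$
*and*
$$F(\tau,g\tau')=\Lambda_g(s,t)\,\frac{u(g\tau')}{\Lambda_g(0,t)}\,\frac{u^*(\tau)}{u^*(\infty)}\,\exp\Big(-\sum_{m\ge1}\frac{s^m}m\big([(\mathcal T_mf)(g\tau')]_{\ge0}-(\mathcal T_mf)(Q_0)\big)\Big).\tag{11}$$
*Here $[\,\cdot\,]_{\ge0}$ discards the negative powers of $t$.*

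*Proof.* Both $D(\infty)$ and $D^t(\infty)=\langle\ell\rangle D(\infty)$ are equivalent to $(\nu/d)J$. So $F$ exists by Lemma 8.

By (4), equation (10) holds up to a character of $G$. Take $g=T$ and $P=\infty$. The element $T^\sigma$ is a power of $T$, and the order of $u$ at $\infty$ is divisible by $d$, hence by $N$. Comparing leading terms shows that the character is trivial on $T$. The conjugates of $T$ generate $G$, which proves (10).

Now expand
$$F(\tau,Q)/u(Q)=\exp\Big(-\sum_{m\ge1}\varphi_m(Q)s^m/m\Big).$$
The $\varphi_m$ are functions on $\mathcal X$ with poles only in $\mathcal C$. Locally, $F(\tau,g\tau')=\Lambda_gU_g$ with $U_g$ a unit of $\mathbb C[[s,t]]$. The logarithm of $\Lambda_g(s,t)/\Lambda_g(0,t)$ contains only negative powers of $t$. The logarithm of $U_g(s,t)/U_g(0,t)$ contains only nonnegative powers.

It follows from (5) that $\varphi_m$ has the principal parts (9). Hence $\varphi_m-\mathcal T_mf$ is constant. The constants are fixed by $F(\tau,Q_0)/u(Q_0)=u^*(\tau)/u^*(\infty)$. This gives (11). ∎

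### The norms of $F$

For $0\le k\le K$, let $G_k=\mathrm{SL}_2(\mathbb Z/2^k)/\pm1$. Its order is $d_k\asymp8^k$, and $d_k/d_{k-1}\le8$. Let $\mathcal L_k(n)$ be the space of functions on $X(2^k)$ whose poles are bounded by those of $x^n$. Define
$$F_k(P,Q)=\prod_{g\in\ker(G\to G_k)}F(P,gQ).$$
The kernel is normal and stable under $\sigma$. So $F_k$ satisfies (10) and descends to $X(2^k)$ in both variables. Since $D$ is effective,
$$F_k\in\mathcal L_k(\nu/d_k)\otimes\mathcal L_k(\nu/d_k).$$

The translates of $Z_{n,v}$ under $1\times G$ contain each graph of determinant $n$ exactly once. Their sum is cut out by $\Psi_n=\prod_{e^2\mid n}\Phi_{n/e^2}$, where $\Phi_1=X-Y$. Comparing divisors gives
$$F_0=\lambda\,(xy)^\nu\,(\Phi_\ell\,\Pi)(1/x,1/y),\qquad \Pi=\prod_{(n,v)\in I_0}\Psi_n^{c(n,v)}.\tag{12}$$
The polynomial $\Pi$ is monic in $X$ and has degree at most $\sqrt\ell N^{O(1)}$ in each variable. Setting $x=0$ shows that $\lambda$ is the product of the leading coefficients of the series $u|g$.

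Put $r_k=\nu/d_k+d_k$. The *table at level $k$* is the family
$$F_k(\tau,g\tau')\bmod(x^{r_k},y^{r_k})\qquad(g\in G_k),$$
written as series in $x^{1/2^k}$ and $y^{1/2^k}$. It has $d_k(2^kr_k)^2=O(\ell^2/2^k)$ coefficients. The table at level 0 is the whole polynomial $F_0$.

We set $z=x^{1/N}$ and $L=Nr_K\asymp\ell/N^2$.

## 6. Computing the table at level $K$

### Precomputation

The following data are computed exactly over $\mathbb Q(\zeta)$ in $N^{O(1)}$ bit operations.

1. **The functions $u_i$.** The divisor of $x^{-\nu_i}u_i$ is supported on the cusps, with multiplicities of size $N^{O(1)}$. So for a suitable $b\le N^{O(1)}$, the form $\Delta^bx^{-\nu_i}u_i$ lies in $M_{12b}$. Its orders at the cusps determine it up to a scalar, and we find it by linear algebra using (M1).

2. **Primitive elements.** For $1\le k\le K$, take $\xi_k=E_6E_4^{-2}(\wp_{(1,0)}+\alpha\wp_{(0,1)})\in\mathcal L_k(1)$, using the forms $\wp$ of level $2^k$. No element $g\ne1$ of $G_k$ fixes both forms. So each such $g$ fixes $\xi_k$ for at most one $\alpha$. Choose $\alpha\in\{1,\dots,d_k\}$ so that the conjugates $\xi_k|g$ are distinct. Their differences have degree at most $d_k$, and hence order at most $d_k$ at $\infty$.

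3. **Equations for $f$.** Normalise $f(Q_0)=0$. For $\omega\in M_{12d+2}$, the residues of $f\omega\Delta^{-d}\,d\tau$ sum to zero. These are linear equations for the coefficients of $s^0,\dots,s^{Nd}$ in $f$ at the cusps, with right-hand sides given by (3). By Serre duality, a solution of the homogeneous system comes from a holomorphic function on $\mathcal X$, that is, a constant. So the normalised system has a unique solution. We compute a left inverse of its matrix.

4. **Small objects.** We compute the polynomials $\Psi_n$ for $n<B$ by the classical $q$-expansion method. For Theorem 3, we also compute the basis described in §8.

Let $\mathfrak d=\mathfrak d_\ell$ be a positive multiple of 6 such that all these data are defined over $\mathbb Z[\zeta,1/\mathfrak d]$. We also require the leading coefficients of all $u_i|g$ and all nonzero $\xi_k|g-\xi_k|g'$ to be units of that ring. A product of denominators and norms gives such a $\mathfrak d$ with $N^{O(1)}$ bits. Put
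$$A=\mathbb Z[\zeta,\,1/(\mathfrak d\,L!)].$$

The computations below are fixed sequences of ring operations in $A$. They use no zero tests and divide only by known units. We may therefore run them in any $A$-algebra $R$.

### Extending expansions

**Lemma 10.** *Let $1\le k\le K$, $\phi\in\mathcal L_k(n)$ and $r\ge\max(n+d_k,d_k^2)$. Suppose the series $\xi_k|g$ are known modulo $x^{2r}$. From the series $\phi|g\bmod x^{n+d_k}$, for all $g\in G_k$, one can compute all $\phi|g\bmod x^r$ at cost $O(k\,\mathsf P(2^kd_kr))$. The computation is linear in $\phi$.*

*Proof.* Write $\xi=\xi_k$, and put
$$\chi(Z)=\prod_g(Z-\xi|g),\qquad H(Z)=\sum_g(\phi|g)\prod_{g'\ne g}(Z-\xi|g').$$
The coefficients of $H$ are $G_k$-invariant elements of $\mathcal L_k(n+d_k-1)$. They are therefore polynomials in $x$ of degree less than $n+d_k$. So the given truncations determine $H$ exactly.

Now $\phi|g=H(\xi|g)/\chi'(\xi|g)$. The denominator is a unit series times a power of $x^{1/2^k}$ with exponent at most $d_k^2$. So it suffices to evaluate modulo $x^{2r}$. Apply (A1) and (A2), noting that $\log d_k=O(k)$. ∎

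**Proposition 11.** *The table at level $K$ can be computed in $\tilde O(dL^2)=\tilde O(\ell^2/N)$ operations in $R$.*

*Proof.* We have $z\in s+s^2\mathbb Z[1/2][[s]]$. So (A3) converts between expansions in $s$ and in $z$ in quasi-linear time. This also provides the required expansions of the $\xi_K|g$.

1. Solve the precomputed system to obtain every $f|g$ modulo $s^{Nd}$. The right-hand sides need $N^{O(1)}$ expansions of length $O(\ell)$, so this is cheap.

2. With $n=\lceil\ell/N\rceil$, we have $x^nf\in\mathcal L_K(n)$. Apply Lemma 10 to obtain every $f|g$ modulo $s^{L^2}$. This takes $\tilde O(dL^2)$ operations.

3. For $m<L$ and $0\le i<L^2/m$, compute $[s^i](\mathcal T_mf)|g$. For odd $m$, use (7). For even $m$, apply (8) to $\mathcal T_{m/2}f$. Only coefficients already computed are needed, and the cost is $\tilde O(L^2)$ for each $g$.

4. Compute the first $L$ coefficients of each $u|g$, counted from its leading term, by binary powering of the $u_i|g$. This is cheap, and it includes $u^*$. Computing $\Lambda_g$ is also cheap: apart from at most two binomials, it is a product of total degree at most $\sqrt\ell N^{O(1)}$.

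5. Evaluate (11) modulo $(s^L,t^L)$, and convert both variables. This takes $\tilde O(L^2)$ operations for each $g$. ∎

## 7. Descent: proof of Theorem 1

**Proposition 12.** *After a cheap precomputation, the table at level $k-1$ can be computed from the table at level $k$ at cost $O(k\,2^{-k}\,\mathsf P(\ell^2))$.*

*Proof.* Expanding the $\xi_k|g$ modulo $x^{2r_{k-1}}$ is cheap.

The coefficient of each power of $x^{1/2^k}$ in $F_k(\tau,\tau')$ is an element of $\mathcal L_k(\nu/d_k)$ as a function of $\tau'$. The table contains exactly the input that Lemma 10 needs for it. So we can raise the precision in $y$ to $r_{k-1}$.

By (10),
$$F_k(g\tau,\tau')=F_k(\tau,(g^\sigma)^{-1}\tau').$$
Thus the same table also lists all conjugates in the first variable. A second round of Lemma 10 raises the precision in $x$ to $r_{k-1}$.

These two rounds apply the lemma $O(2^kr_{k-1})=O(\ell/4^k)$ times. Each application costs $O(k\,\mathsf P(2^k\ell))$. Since $\mathsf P(2^k\ell)\le(2^k/\ell)\,\mathsf P(\ell^2)$, the total is $O(k2^{-k}\mathsf P(\ell^2))$.

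Finally, $F_{k-1}(\tau,g\tau')$ is the product of the at most eight series $F_k(\tau,g'\tau')$ with $g'\in G_k$ above $g$. For all $g$ together, this takes $O(8^k)$ multiplications of series with $O(\ell^2/16^k)$ coefficients. They cost $O(2^{-k}\mathsf P(\ell^2))$. ∎

*Proof of Theorem 1.* The integer $\mathfrak d\,L!$ has $O(\ell\log\ell/N^2)$ bits. Put
$$a=2^{\lceil 100\,\ell\log\ell/N\rceil}\,\mathfrak d\,L!,\qquad R=\mathbb Z/(a^{N/2}+1).$$
The element $a$ is a unit of $R$ and a root of $Z^{N/2}+1$. So $\zeta\mapsto a$ makes $R$ an $A$-algebra.

The modulus has $O(\ell\log\ell)$ bits, and it exceeds twice the absolute value of every coefficient of $\Phi_\ell$. It therefore suffices to compute $\Phi_\ell$ over $R$. By Kronecker substitution we may take $\mathsf P(n)=O(\mathsf M(n\ell\log\ell))$ bit operations.

Each operation in $R$ costs $\tilde O(\ell)$. Hence Proposition 11 and all the cheap computations cost $\tilde O(\ell^3/N)=o(\ell^3)$ bit operations.

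By Proposition 12, the descent to $F_0$ costs
$$O\Big(\sum_{k\ge1}k2^{-k}\,\mathsf P(\ell^2)\Big)=O(\mathsf P(\ell^2)).$$

It remains to use (12). The constant $\lambda$ is a known unit. The polynomial $\Pi$ has $\ell N^{O(1)}$ coefficients and is cheap to compute. The substitution $X=Y^{\nu+1}$ turns division by $\Pi$ into one division by a monic univariate polynomial, in degree $O(\ell^2)$. This costs $O(\mathsf P(\ell^2))$ and yields $\Phi_\ell$.

The total is $O(\mathsf M(\ell^3\log\ell))$. ∎

## 8. Evaluation: proof of Theorem 3

Take $R=\mathbb F_q[Z]/(Z^{N/2}+1)$. It is an $A$-algebra because $p>\ell>L$ and $p\nmid\mathfrak d$. One operation in $R$ costs $\tilde O(N)$ operations in $\mathbb F_q$, so we must first save another factor $N$ in Proposition 11.

**Step 1: one series per cusp.** Replacing $g$ by $gT^b$ multiplies the local parameter by $\zeta^b$. So it suffices to compute the table for $h$ representatives $g$ of $G/\langle T\rangle$. We claim that this takes $\tilde O(hL^2)$ operations in $R$.

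This is immediate for every part of Proposition 11 except the evaluation of $H$ and $\chi'$ at the series $\xi_K|g$, to $z$-precision $O(L^2)$. Computing $H$ and $\chi$ themselves is cheap. For $0\le i\le K$, put
$$\chi_{g,i}(Z)=\prod_{b\bmod N,\ 2^i\mid b}(Z-\xi_K|gT^b).$$
This polynomial has degree $N/2^i$, and its coefficients are series in $z^{N/2^i}$. So it has $O(L^2)$ coefficients in $R$ at the required precision. Starting from $\chi_{g,K}=Z-\xi_K|g$, we obtain $\chi_{g,i-1}$ by multiplying $\chi_{g,i}$ by its image under $z\mapsto\zeta^{2^{i-1}}z$.

By (A2), applied to series in $x$, we reduce $H$ and $\chi'$ modulo all the $\chi_{g,0}$ in $\tilde O(dL^2/N)$ operations. We then reduce successively modulo $\chi_{g,1},\dots,\chi_{g,K}$, in $\tilde O(L^2)$ operations per cusp. This proves the claim.

**Step 2: a basis over the $j$-line.** Let $\mathcal O_n=j^n\mathcal L_K(n)=\Delta^{-n}M_{12n}$. Expansions at the $h$ cusps lie in $\mathcal E=\mathbb C[[z]]^h\cong\mathbb C[[x]]^d$.

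The map $\phi\mapsto x^n\phi$ embeds $\mathcal O_n/\mathcal O_{n-1}$ in $\mathcal E/x\mathcal E$, and the images increase with $n$. By Riemann–Roch they fill the space when $n=2$, because $d>2\,\mathrm{genus}(\mathcal X)-2$.

Using (M1), choose $b_i\in\mathcal O_{n_i}$ for $1\le i\le d$, with $n_i\le2$, whose images form a basis adapted to this filtration. By induction on $n$, every $\phi\in\mathcal O_n$ is uniquely of the form
$$\phi=\sum_iC_i(j)\,b_i,\qquad\deg C_i\le n-n_i.$$

Let $W(x)$ be the $d\times d$ matrix of expansions of the $x^{n_i}b_i$. Let $\mathcal B_i(j)$ be the matrix of multiplication by $b_i$ in this basis. We include the $b_i$, the $\mathcal B_i$ and $W(0)^{-1}$ in the precomputed data.

Multiplying the expansions of $x^n\phi$ by $W^{-1}$, modulo $x^{n+1}$, gives the polynomials $x^{n-n_i}C_i(1/x)$. Thus each $C_i(j_0)$ is a linear form in those expansions. For $n=\nu/d$, the coefficients of these linear forms are cheap to compute: they are the partial values in Horner's rule applied to the entries of $W^{-1}$.

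**Step 3: specialisation.** Write
$$j(\tau')^{\nu/d}F(\tau,\tau')=\sum_iC_i(\tau,j(\tau'))\,b_i(\tau'),\qquad C_i(\cdot,Y)\in\mathcal L_K(\nu/d)[Y].$$
By (10) and Step 2, the $d^2$ series $C_i(g\tau,j_0)\bmod z^L$ are obtained from one matrix product. Its factors are the $L\times hL$ matrix of table coefficients and a cheaply computed $hL\times d^2$ matrix.

By Coppersmith's theorem [C], for each fixed $\eta>0$ an $L\times L$ matrix can be multiplied by an $L\times L^{0.1}$ matrix in $O(L^{2+\eta})$ operations. We have $d^2\le L^{0.1}$. So our product takes $O(hL^{2+\varepsilon/2})$ operations.

Lemma 10 is linear, so it commutes with the substitution $Y=j_0$. It cheaply extends the $C_i(\tau,j_0)$ to precision $x^{\nu+1}$. The norm is the determinant of multiplication, so (12) gives
$$\det\Big(\sum_iC_i(\tau,j_0)\,\mathcal B_i(j_0)\Big)=\lambda\,x^\nu\,\Phi_\ell(1/x,j_0)\,\Pi(1/x,j_0).$$
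A division-free computation of this determinant is cheap. So is the final division by the monic polynomial $\Pi(X,j_0)$.

The total is $\tilde O(NhL^{2+\varepsilon/2})\subseteq\tilde O(\ell^{2-\varepsilon/2})$ operations in $\mathbb F_q$. Take $\delta=\varepsilon/3$. ∎
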